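# Wobbling kinks in φ⁴ theory: exact solutions obeying the decay law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the φ⁴ equation has finite-energy solutions, arbitrarily close to the kink, which follow the asymptotic expansion of the wobbling kink to any prescribed order for an infinite time. Their wobbling amplitude obeys the $t^{-1/2}$ law, and their radiation decays as $t^{-1/2}$ uniformly in space. The front of the second harmonic is described by a self-similar solution of the cubic Schrödinger equation. The nonlinear frequency shift is obtained in closed form.

## I. Introduction

The φ⁴ theory is the standard model of a domain wall between two degenerate vacua. In the units of Ref. [1] its field obeys

$$\phi_{tt}-\phi_{xx}-2\phi+2\phi^3=0,\tag{1}$$

and the wall is the kink $\phi_0=\tanh x$. The linearised operator $L=-\partial_x^2+4-6\operatorname{sech}^2x$ has the eigenfunction $Y=\operatorname{sech}x\tanh x$ with eigenvalue $\omega_0^2=3$. A kink with this mode excited, $\phi\approx\phi_0+(ae^{i\omega_0t}+c.c.)Y$, is known as the wobbling kink. It radiates at the frequency $2\omega_0$ and slowly loses energy.

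The wobbling kink was observed by Getmanov [2] and expanded to second order by Segur [3]. Energy balance suggests that $|a|\sim t^{-1/2}$ [4,5]. Barashenkov and Oxtoby [1] used multiple scales to derive the amplitude equation

$$ia_t=-\tfrac12\omega_0\zeta|a|^2a+O(|a|^5),\tag{2}$$

finding $\zeta_I=\operatorname{Im}\zeta$ analytically and $\zeta_R=\operatorname{Re}\zeta$ numerically. Their derivation is formal. For an initial amplitude $\epsilon$, it covers times of order $\epsilon^{-2}$.

Turning to rigorous work, Kowalczyk, Martel and Muñoz [6] proved that small odd finite-energy perturbations of the kink decay locally, without a rate. (See [7] for extensions to other models.) Delort and Masmoudi [8] obtained rates for smooth localised odd data, up to times $\epsilon^{-4+c}$ with any $c>0$. Rates for all times are known for modified models with a weaker far-field nonlinearity [9,10]. The strongest such result, due to Chen, Diebou, Kairzhan and Pusateri [10], allows a quartic one; these authors describe the construction of global dispersive solutions near the φ⁴ kink itself as out of reach. To our knowledge, no solution of (1) has been shown to obey the $t^{-1/2}$ law as $t\to\infty$.

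The aim of this paper is to construct such solutions. The obstacle is that the radiation is not linear at late times. At its front it has amplitude $t^{-1/2}$, with a coefficient that cannot be made small. We resolve the front and the regions around it to arbitrary order, and then show that the expansion is followed by an exact solution. The result is an existence theorem and makes no claim about all small initial data.

Section II sets up the method. The core of the kink is treated in section III and the far field in section IV; the expansions are joined in section V. Section VI bounds the growth of perturbations, and section VII establishes the decay law. Section VIII discusses the result.

## II. The method

We build an approximate solution whose residual is $O(t^{-K/2})$, with $K$ any integer. We then show that perturbations of it grow at most as a power of $t$ which is *independent of $K$*. For large $K$ the residual can therefore be removed by integrating backwards from $t=\infty$. This strategy is borrowed from constructions of multisoliton and blow-up solutions [11,12].

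All solutions will be odd, so it suffices to describe $x\ge0$. Away from the kink we put $\phi=1+u$, so that

$$\Box u+4u+6u^2+2u^3=0,\qquad \Box=\partial_t^2-\partial_x^2.\tag{3}$$

For $p=(\Omega,k)$ with $\Omega\in\omega_0\mathbb Z$, let $\theta_p=\Omega t-kx$, $p^2=\Omega^2-k^2$ and $\partial_p=\Omega\partial_t+k\partial_x$. Then

$$(\Box+4)(e^{i\theta_p}A)=e^{i\theta_p}\left[(4-p^2)A+2i\partial_pA+\Box A\right].$$

We call $p$ *free* if $p^2=4$. The Minkowski product of two free vectors satisfies $|p\cdot q|\ge4$, so their sum is never free.

The outgoing $n$th harmonic, $n\ge2$, has the free vector $p_n=(n\omega_0,k_n)$ with $k_n=\sqrt{3n^2-4}$. Its phase is $\theta_n$ and its group velocity is $c_n=k_n/(n\omega_0)$. The rays $x=c_nt$ are the *fronts*, and the regions between them are the *sectors*. At the $n$th front, free vectors other than $\pm p_n$ are called *transversal*.

Near that front we write $c_n=\tanh\chi_n$ and use the coordinates

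$$t=\rho\cosh(\chi_n+\chi),\quad x=\rho\sinh(\chi_n+\chi),\quad s=2\sinh\tfrac\chi2,\quad y=s\sqrt\rho .$$

In these, $\theta_n=2\rho+y^2$ exactly. With $T=\rho\cosh\chi$ and $X=\rho\sinh\chi$, we have $\partial_{p_n}=2\partial_T$ and

$$\partial_T=\Big(1+\frac{s^2}2\Big)\partial_\rho-\frac s\rho\Big(1+\frac{s^2}4\Big)\partial_s,\qquad \partial_X=\sqrt{1+\frac{s^2}4}\,\Big[\frac1\rho\Big(1+\frac{s^2}2\Big)\partial_s-s\,\partial_\rho\Big].\tag{4}$$

We expand in powers $t^{-\lambda}\ln^lt$ or $\rho^{-\lambda}\ln^l\rho$ with complex $\lambda$, and call $\operatorname{Re}\lambda$ the order. It is the *outer* order when $x/t$ is held fixed. It is the *inner* order when $y$ (or, in the core, $x$) is held fixed. The series in each region is real and has finitely many terms below any given order. All asymptotic expansions may be differentiated termwise.

Where a front meets a sector, both series re-expand in *monomials*

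$$e^{i(\theta_p+my^2)}\rho^{-\lambda}|s|^\mu\ln^l\!\rho\,\ln^{l'}\!|s|,\qquad m\in\mathbb Z,$$

of outer order $\operatorname{Re}\lambda$ and inner order $\operatorname{Re}(\lambda+\mu/2)$. Differentiating the exponential lowers neither order. Differentiating the other factors raises the outer order by 1 and the inner order by at least $\frac12$.

At the edge of the core the monomials are $e^{i\theta_p}t^{-\lambda}(x/t)^\mu\ln^lt$, of inner order $\operatorname{Re}\lambda+\mu$. Two neighbouring expansions *match* if they agree on all monomials with both orders at most $K$.

Each far-field series is split as $u=U+V$ into terms with resonant and nonresonant phases. For plane waves, resonant means free. The splitting will always have two properties:

1. On a nonresonant term, $\Box+4$ is multiplication by a divisor $d$ (for a plane wave, $d=4-p^2$), plus an operator that raises the order by at least $\frac12$.
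2. The sum of two resonant phases is nonresonant.

If $u$ has order at least $\frac12$, the nonresonant part of (3) determines $V$ from $U$ uniquely, by iteration. What remains is the *reduced equation*

$$(\Box+4)U+\mathcal N(U)=0.\tag{5}$$

By the second property, $\mathcal N$ consists of products of at least three terms of $U$ or their derivatives. For a single wave $U=Ae^{i\theta}+c.c.$, the leading terms are

$$V=-3|A|^2+\big(\tfrac12A^2e^{2i\theta}+c.c.\big),\qquad \mathcal N=-24|A|^2Ae^{i\theta}+c.c.\tag{6}$$

## III. Expansion near the core

We first continue the expansion of Ref. [1] to all orders. With $z=ae^{i\omega_0t}$, let

$$\phi=\phi_0+\eta,\qquad \eta=\sum_{j+k\ge1}z^jz^{*k}\eta_{jk}(x),\qquad a_t=a\sum_{j\ge1}F_j|a|^{2j},\tag{7}$$

where $\eta_{10}=Y$ and $\eta_{kj}=\eta_{jk}^*$. Substituting into $\eta_{tt}+L\eta+6\phi_0\eta^2+2\eta^3=0$ gives, for $m=j-k\ge0$,

$$(L-3m^2)\eta_{jk}=S_{jk}-2i\omega_0F_kY\delta_{m1},\tag{8}$$

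with $S_{jk}$ determined by lower orders.

We solve (8) among smooth odd functions which, as $x\to+\infty$, equal a finite sum of polynomials times $e^{i\xi x}$, $\xi$ real, up to $O(e^{-bx})$ for every $b<1$. The polynomial part of $S_{jk}$ is removed by solving an equation with constant coefficients, which raises the degree by at most one. An exponentially decaying source remains, and there are three cases.

- For $m=0$, the operator $L$ is invertible on odd functions.
- For $m=1$, orthogonality to $Y$ fixes $F_k$, and we require $\int\eta_{jk}Y\,dx=0$.
- For $m\ge2$, the odd homogeneous solution contains both $e^{\pm ik_mx}$. We use it to make the polynomial multiplying $e^{+ik_mx}$ vanish at $x=0$. This is the condition that no wave is incident on the kink.

By induction, the polynomials in $\eta_{jk}$ have degree at most $\frac12(j+k)-1$, since those in $S_{jk}$ then have degree at most $\frac12(j+k)-2$.

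The first orders reproduce Ref. [1]:

$$\eta_{11}=(2\tanh x-3x)\operatorname{sech}^2x,\qquad (L-12)\eta_{20}=-6\phi_0Y^2,$$

with $\eta_{20}\sim\mathcal Je^{-ik_2x}$ as $x\to+\infty$ for a constant $\mathcal J$. Also $F_1=\frac i2\omega_0\zeta$, where

$$\zeta=\int\left[6\phi_0Y^2(\eta_{11}+\eta_{20})+3Y^4\right]dx.\tag{9}$$

Appendix C evaluates this integral:

$$\zeta_R=10-48\sum_{n=1}^\infty\frac n{(n^2+2)^2},\qquad \zeta_I=\frac{6\sqrt2\,\pi^2}{\sinh^2(\sqrt2\,\pi)}.\tag{10}$$

The first expression agrees with the numerical value $-0.8509$ of Ref. [1].

Put $\gamma=\omega_0\zeta_I$ and $\sigma=\zeta_R/(2\zeta_I)$. Then $(|a|^{-2})_t=\gamma+O(|a|^2)$. Integrating successively for $|a|^{-2}$ and for $\arg a$ gives a formal solution

$$a=(\gamma t)^{-1/2}t^{i\sigma}\Big[1+\sum_{j\ge1}t^{-j}P_j(\ln t)\Big],\tag{11}$$

with polynomials $P_j$. Equations (7) and (11) define the *core series*. Dropping its exponentially decaying parts leaves a formal solution of (3). By the bound on the degrees, its monomials have outer order at least 1.

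## IV. Radiation in the far field

We now proceed outwards, through sectors and fronts in turn.

### A. Filling a sector

Suppose that the region to the left of a sector supplies a formal solution of (3) made of monomials of inner order at least $\frac12$. Suppose that only finitely many of them have both orders below any given bound, and that

$$u=\big(\rho^{-1/2}W(s)e^{i\Theta}+c.c.\big)+(\text{outer order}\ge1),\qquad \Theta=2\rho-6|W(s)|^2\ln\rho.\tag{12}$$

Here $W=W_0s^{i\nu}+\dots$ is a series in $s^\mu\ln^ls$, with $\nu$ real and $\operatorname{Re}\mu>0$ in the omitted terms. The factor $\rho^{-6i|W|^2}$ is expanded about $|W_0|^2$. The phase $\Theta$ is the familiar one of Klein–Gordon modified scattering [13]. For the first sector the hypothesis holds with $W=0$ and with $(t,x/t)$ in place of $(\rho,s)$.

By Borel's lemma, $W$ is the expansion of a function. We cut this function off to $0<s\le\delta$. The sector solution is sought as a sum of terms

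$$e^{i(\theta_p+m\Theta)}\rho^{-\lambda}\ln^l\!\rho\;A(s),$$

where $A$ is smooth in the open sector, has an expansion at $s=0$, and vanishes for $s>\delta$ if $m\ne0$.

The resonant phases are $\pm\Theta$ and the free $\theta_p$. Any other phase has the divisor

$$d=4-(p+m\hat p)^2,\qquad \hat p=2(t,x)/\rho.$$

This is a nonzero constant if $m=0$ or $p=0$. Otherwise it is a nonconstant combination of $1$, $\cosh\chi$ and $\sinh\chi$, with at most a double zero at $s=0$. Each division by $d$ therefore lowers the inner order by at most 1. Only finitely many phases will occur, and their list does not depend on $\delta$. We choose $\delta$ so small that none of their divisors vanishes in $0<s\le\delta$.

Rewrite (12) with these phases, and let $K'$ be large. As the initial $U$, take the $W$ term together with the resonant monomials of outer order in $[1,K]$ and inner order at most $K'$, cut off at $s=\delta$.

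The residual of (5) then has outer order at least 2, because the terms of order $\frac32$ cancel by (6) and the choice of $\Theta$. Its terms of outer order at most $K+1$ have inner order at least $K'-C(K)$. Indeed, (12) is a formal solution, and these terms involve a bounded number of divisions.

To leading order, corrections $\rho^{-1/2}Be^{i\Theta}+c.c.$ and $Ae^{i\theta_p}+c.c.$ change the corresponding coefficients of the residual by

$$\rho^{-3/2}\left[4i\rho\partial_\rho B-24(|W|^2B+W^2B^*)\right],\qquad 2i\partial_pA+\rho^{-1}q_p(s)A.\tag{13}$$

Here $q_p=-|W|^2[24+144(d_+^{-1}+d_-^{-1})]$, with $d_\pm=-4\mp2p\cdot\hat p$, is real and bounded.

The first operator in (13) is proportional to $\rho\partial_\rho$ plus a nilpotent matrix acting on $(B,B^*)$. It is inverted algebraically on terms of positive order. The second gives first-order linear differential equations in $s$, regular in the open sector and at worst regular singular at $s=0$. We take the solution that vanishes at $s=0$ as fast as the source. Powers of $\ln\rho$ are treated in descending order.

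Cancelling the residual in this way raises its outer order by at least $\frac12$. It lowers the inner order by an amount that depends only on $K$. After at most $2K$ rounds, (5) holds through outer order $K+1$. If $K'$ is large enough, all the changes to $U$ and $V$ have inner order greater than $K$.

We truncate $U+V$ at outer order $K$. *The resulting sector sum solves (3) through outer order $K$ and matches (12).*

### B. Approaching a front

Near the right edge of a sector, $s\to0^-$, only plane waves are present. The coefficient $U_p$ of $e^{i\theta_p}$ obeys

$$2i\partial_pU_p=-\Box U_p-\mathcal N_p(U).\tag{14}$$

At each outer order the right-hand side is known from lower orders. At $s=0$ the equation is regular for transversal $p$, and regular singular for $\pm p_n$. Hence all coefficients have expansions in $|s|^\mu\ln^l|s|$.

We claim that the inner order is at least 1 for transversal waves and at least $\frac12$ for $\pm p_n$. Inductively, the right-hand side of (14) has inner order at least $\frac32$. By (4), integration lowers this by $\frac12$ for a transversal wave and by 1 for $\pm p_n$. A homogeneous solution has outer order $\operatorname{Re}\lambda\ge1$. In the transversal case it is smooth at $s=0$. For $\pm p_n$ it is $|X|^{-\lambda}\ln^l|X|$, of inner order $\frac12\operatorname{Re}\lambda$. This proves the claim.

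In the first sector, the terms of outer order 1 solve $\partial_pU_p=0$ and match the core. They are therefore

$$\frac{\mathcal J}\gamma\Big(t-\frac x{c_2}\Big)^{-1+2i\sigma}e^{i\theta_2}+c.c.=\kappa_0|X|^{-1+2i\sigma}e^{i\theta_2}+c.c.,\tag{15}$$

with $\kappa_0=2^{1/2-i\sigma}\mathcal J/\gamma$. For $n\ge3$ the wave $p_n$ has no term of outer order 1, and we put $\kappa_0=0$. (This is shown in subsection D, using only the regions already constructed.)

By (4) and (6), the part $A$ of $U_{p_n}$ with inner order $\frac12$ obeys, in the variables $(\rho,y)$, the cubic Schrödinger equation

$$4i\big(\rho\partial_\rho-\tfrac12y\partial_y\big)A-A_{yy}-24\rho|A|^2A=0.$$

The operator $\rho\partial_\rho-\frac12y\partial_y$ is injective on sums of monomials with inner order $\frac12$ and outer order above 1. So $A$ is determined by its part of outer order 1. Through outer order $K$ it therefore equals $\rho^{-1/2+i\sigma}f(y)$, where

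$$f''+2iyf'+(2i+4\sigma)f+24|f|^2f=0,\qquad f\sim|y|^{-1+2i\sigma}\sum_{j\ge0}\kappa_jy^{-2j}\quad(y\to-\infty).\tag{16}$$

This is the Painlevé IV reduction of the Schrödinger equation [14,15].

### C. Crossing a front

Let $\mathcal A$ be the class of smooth functions of $y$ that have expansions at $\pm\infty$ in $e^{imy^2}|y|^\mu\ln^l|y|$, with only $m=0$ at $-\infty$. We call $\operatorname{Re}\mu$ the *degree*. A *front series* consists of terms $e^{i\theta_p}\rho^{-\beta}\ln^l\!\rho\,A(y)$ with $A\in\mathcal A$. Such a term is resonant when $p$ is free.

We call the resonant part $U$ *admissible* if its monomials at $y=+\infty$ have outer order

- at least $\frac12$ for the phases $\pm2\rho=\pm(\theta_n-y^2)$,
- at least 1 for plane waves,
- at least 2 for all other phases.

If $U$ is admissible, the residual of (5) at $+\infty$ has outer order

$$\ge\tfrac32\ \text{ for the phases }\pm2\rho,\qquad \ge2\ \text{ for all others}.\tag{17}$$

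Indeed, $\Box+4$ raises the outer order of the first two kinds by at least 1. Moreover $\mathcal N$ is at least cubic, and a resonant product of factors with phases $\pm2\rho$ again has phase $\pm2\rho$.

The leading term of our series is $U_0=\rho^{-1/2+i\sigma}f(y)e^{i\theta_n}+c.c.$, with $f=0$ for $n\ge3$. Corrections $\rho^{-1/2\pm i\sigma-b}f_\pm(y)e^{\pm i\theta_n}$ cancel the residual terms $\rho^{-3/2\pm i\sigma-b}S_\pm(y)e^{\pm i\theta_n}$ provided

$$\begin{aligned}f_+''+2iyf_+'+(2i+4\sigma+4ib+48|f|^2)f_++24f^2f_-&=S_+,\\ f_-''-2iyf_-'+(-2i+4\sigma-4ib+48|f|^2)f_-+24f^{*2}f_+&=S_-.\end{aligned}\tag{18}$$

Appendix A proves two facts.

**(a)** Problem (16) has a solution $f\in\mathcal A$, and $U_0$ is admissible. As $y\to+\infty$, $f=W_0e^{-iy^2}y^{i\nu}+O(1/y)$ with $\nu=-2\sigma-12|W_0|^2$.

**(b)** Let $\operatorname{Re}b>0$, and let $S_\pm\in\mathcal A$ satisfy (17). Then (18) has a solution in $\mathcal A$ which gives an admissible correction. Its degree at $-\infty$ does not exceed that of the source.

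To start the construction, re-expand the resonant part of the sector sum on the left. Replace its monomials of inner order $\frac12$ by $U_0$. Multiply the others by a smooth function equal to 1 for $y<-2$ and to 0 for $y>-1$. This $U$ is admissible, and $U-U_0$ has inner order at least $\frac12+\varepsilon_0$ for some $0<\varepsilon_0\le\frac12$. At $-\infty$ its residual has outer order above $K+1$.

Suppose the residual has inner order at least $\ell+1$ in the components $\pm p_n$, and at least $\ell+\frac12$ in the transversal ones. This holds initially with $\ell=\frac12+\varepsilon_0$. We remove the terms at exactly these orders by corrections of inner order $\ell$, taking the highest power of $\ln\rho$ first and keeping the series real.

For $\pm p_n$ we use (b). No transversal correction enters (18), since $p_n\pm2p_n$ is either $-p_n$ or not free.

For a transversal wave, the leading part of $\partial_p$ is a nonzero multiple of $\rho^{-1/2}\partial_y$. We take the antiderivative that has no constant term at $-\infty$. The transversal residual always has inner order at least $\frac32$, so this correction has inner order at least 1. Its constant term at $+\infty$ thus has outer order at least 1, and by (17) the correction is admissible.

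All remaining effects of a correction are of higher inner order, by at least $\varepsilon_0$. The process therefore yields an admissible formal solution of (5). Every correction has outer order above $K$ at $-\infty$, so this solution matches the sector on the left.

It remains to verify (12) at $+\infty$. The monomials of outer order below 1 sum to $\rho^{-1/2}\mathcal We^{2i\rho}+c.c.$, and by (a) the leading term of $\mathcal W$ is $W_0s^{i\nu}\rho^{-6i|W_0|^2}$. Equations (5) and (6) give, at fixed $s$,

$$\rho\partial_\rho\mathcal W=-6i|\mathcal W|^2\mathcal W\tag{19}$$

up to terms of outer order at least $\frac12$.

Suppose $\mathcal W$ contained monomials of outer order in $(0,\frac12)$. Those of least inner order would solve the linearisation of (19) about the leading term. But all solutions of that linearisation are $\rho^{-6i|W_0|^2}$ times a linear function of $\ln\rho$, and so have outer order zero. Hence (19) holds exactly, and $\mathcal W=W\rho^{-6i|W|^2}$ with $W=\mathcal W|_{\rho=1}$.

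*Thus the front series matches the sector on its left and supplies the data (12) for the sector on its right.*

### D. Only finitely many fronts are needed

Harmonics can combine into new free waves; for example, $10p_2-p_{18}=(2\omega_0,-k_2)$. We must check that this does not produce infinitely many waves of order at most $K$.

Define the *weight* of a free wave in a region as follows. In a sector it is the least outer order of the wave. At a front it is the least inner order if the wave is transversal, and twice the least inner order for $\pm p_n$. All weights are at least 1.

Put $\Sigma_{1/2}=\emptyset$. For $\alpha=1,\frac32,\dots,K$, let $\Sigma_\alpha$ consist of

- the free vectors occurring in core monomials of inner order at most $\alpha$;
- the free vectors $q+mp_n$, where $n\ge2$, $|m|\le2\alpha+2$, and $q\ne0$ is a sum of at most $2\alpha+2$ elements of $\Sigma_{\alpha-1/2}$.

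These sets are finite. For $m\neq0$ the condition $(q+mp_n)^2=4$ fixes $q\cdot p_n$, and a line meets the hyperbola $p^2=4$ at most twice. Note that $\Sigma_1\subset\{\pm p_2\}$.

We show by induction on $\alpha$ that *a wave of weight at most $\alpha$ in any region belongs to $\Sigma_\alpha$.* Otherwise, take the leftmost region where some $p\notin\Sigma_\alpha$ has weight at most $\alpha$. Consider a term of this wave of least order, with the highest power of the logarithm.

*Transversal wave at a front.* A product in $\mathcal N_p$ with a transversal factor outside $\Sigma_{\alpha-1/2}$ has order above $\alpha+\frac12$. Any other product of order at most $\alpha+\frac12$ would put $p$ in $\Sigma_\alpha$. So our term has no source and is constant in $y$. By matching, it occurs in the preceding sector.

*The wave $\pm p_n$ at its own front, $n\ge3$.* Let the term be $\rho^{-\beta}\ln^l\!\rho\,A(y)$. Every factor now has order above $\frac12$. Hence a product containing $\pm p_n$, or a transversal wave outside $\Sigma_{\alpha-1/2}$, has order above $\operatorname{Re}\beta+1$. The other products are excluded as before, so $A''+2iyA'+4i\beta A=0$. By Appendix A, a nonzero solution cannot decay faster than every power at $-\infty$. Its leading power is therefore $|y|^{-2\beta}$, and the wave occurs in the preceding sector with order $2\operatorname{Re}\beta\le\alpha$.

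*A sector.* A product with a plane-wave factor outside $\Sigma_{\alpha-1/2}$ has order above $\alpha+1$, unless it is the term $q_pA$ of (13). So our term solves $2i\partial_pA+\rho^{-1}q_pA=0$. Since $q_p$ is real, its modulus at $s=0$ behaves as a nonzero constant if $p$ is transversal there, and as $s^{-\operatorname{Re}\lambda}$ otherwise. By matching, the wave has weight at most $\alpha$ at the preceding front, or inner order at most $\alpha$ in the core.

Each case is a contradiction. The statement for $\alpha=1$ is the fact used in subsection B.

Now choose $n_0\ge2$ so that $\Sigma_K$ contains no $p_n$ with $n>n_0$. Beyond the front $n_0$, the same count shows that the equations for such $p_n$ have no source through order $K+1$, and we solve them by zero. The equations for $p\in\Sigma_K$ are regular in all directions $c_{n_0}<x/t\le\infty$. Using $r=\sqrt{t^2+x^2}$ in place of $\rho$ beyond $s=\delta$, we continue this last sector sum up to the $x$-axis.

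## V. The uniform approximation

Truncate the core and front series at inner order $K$. We use the former for $x\le2t^{1/2}$, the latter for $|s|\le2\rho^{-1/4}$, and the sector sums where $x\ge t^{1/2}$ and $|s|\ge\rho^{-1/4}$. Join them by a partition of unity with bounded derivatives, and extend the result to an odd function $\Phi(x,t)$.

Both orders of every monomial are at least $\frac12$. Up to logarithms, this gives the following estimates, which also hold for derivatives.

- A core or front term of inner order $\beta$ is $O(t^{-\beta/2-1/4})$ in its zone.
- A sector term of outer order $\lambda$ is $O(r^{-\lambda/2-1/4})$ in its zone.
- In an overlap, a monomial of orders $\beta$ and $\lambda$ is $O(t^{-(\beta+\lambda)/2})$.

Each truncated sum has a residual of order above $K$, and neighbouring sums match. Hence

$$R\equiv\Box\Phi-2\Phi+2\Phi^3=O(r^{-K/2}).\tag{20}$$

There is also a constant $C_0$, *independent of $K$ and $\delta$*, such that for sufficiently large $t$

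$$|\Phi-\phi_0|+|\partial_{t,x}(\Phi-\phi_0)|\le C_0t^{-1/2}\quad\text{for all }x,\tag{21}$$

$$|\Phi-\phi_0-(z_0+z_0^*)Y|\le C_0t^{-1}\quad\text{for }|x|\le t/2,\tag{22}$$

where $z_0=(\gamma t)^{-1/2}t^{i\sigma}e^{i\omega_0t}$.

To see (21), note that the only terms which are not $o(t^{-1/2})$ are $z_0Y$, $U_0$ and the $W$ terms. The first two do not depend on $K$. For small $\delta$ we have $|W|\le|W_0|+1$ at the front $n=2$. At the other fronts $W_0=0$, so $W$ is as small as we please. In (22), the only terms which are not $o(t^{-1})$ are (15) and those containing $\eta_{11}$ and $\eta_{20}$.

Let $\|\cdot\|$ denote the norm of $H^1\times L^2$. Using (21) in the cones $|s|\le\delta$, and the outer orders elsewhere, we obtain

$$\limsup_{t\to\infty}\|(\Phi-\phi_0,\Phi_t)\|^2\le C(K)\,\delta.\tag{23}$$

## VI. Linear perturbations

Consider odd solutions of

$$\Box w+(6\Phi^2-2)w=0.\tag{24}$$

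A direct energy estimate would allow growth like $e^{C\sqrt t}$. We improve on this using Shatah's normal form [16] in the far field and Kato smoothing [17] near the kink. All constants in this section depend only on $C_0$, and $t$ is large.

Let $\psi$ be $|\Phi|-1$ multiplied by a smooth even function of $x/t$, equal to 0 for $|x|\le t/4$ and to 1 for $|x|\ge t/2$. By (20)–(22),

$$6\Phi^2-2=4-6\operatorname{sech}^2x+12(z_0+z_0^*)\phi_0Y+12\psi+O(t^{-1}),$$

$$|\psi|+|\partial_{t,x}\psi|\le Ct^{-1/2},\qquad|(\Box+4)\psi|\le Ct^{-1}.$$

Write $M[g,h]$ for the bilinear operator that maps $(e^{i\xi_1x},e^{i\xi_2x})$ to $M(\xi_1,\xi_2)e^{i(\xi_1+\xi_2)x}$. With $D=8(3+\xi_1^2+\xi_1\xi_2+\xi_2^2)$, define

$$Q_1=\frac{2-\xi_1\xi_2}D[\psi,w]+\frac1D[\psi_t,w_t],$$

$$Q_2=-\frac{2+\xi_2(\xi_1+\xi_2)}D[\psi_t,w]-\frac{2+\xi_1(\xi_1+\xi_2)}D[\psi,w_t].$$

If $\psi$ and $w$ were annihilated by $\Box+4$, we would have $\partial_tQ_1=Q_2$ and $(\Box+4)Q_1=\psi w$. This follows from the identity

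$$2(4+\xi_1^2)(4+\xi_2^2)-2(2-\xi_1\xi_2)^2=D.$$

The kernel of $1/D$ is the Green's function of a massive elliptic operator in the plane. It and its gradient are integrable and decay exponentially. Placing the factor $\xi_1+\xi_2$ on the kernel gives $\|(Q_1,Q_2)\|\le Ct^{-1/2}\|(w,w_t)\|$.

Thus $\mathbf v=(w+12Q_1,\;w_t+12Q_2)$ is odd and has a norm equivalent to that of $(w,w_t)$. Differentiating it cancels the term $12\psi w$ and leaves

$$\mathbf v_t=J\mathbf v-\big(0,\,12(z_0+z_0^*)\phi_0Yv_1\big)+\mathbf G,\qquad\|\mathbf G\|\le Ct^{-1}\|\mathbf v\|,\tag{25}$$

where $J\mathbf v=(v_2,-Lv_1)$.

Here $\mathbf G$ contains the $O(t^{-1})$ part of the potential and the localised potentials applied to $Q_1$. It also contains $Q_{1,2}$ with $\psi_t$ replaced by $(\Box+4)\psi$, or with $w_t$ replaced by $(\Box+4)w$. The contributions of $6\operatorname{sech}^2x$ are exponentially small in $t$, since $\psi$ vanishes for $|x|\le t/4$. Every other contribution carries a factor $t^{-1}$ or two factors $t^{-1/2}$.

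Split $\mathbf v=(b_1Y,b_2Y)+\mathbf v_c$, with both components of $\mathbf v_c$ orthogonal to $Y$. Take an interval $[t_1,t_2]$ with $t_2\le(1+\varepsilon)t_1$, and let $\mathcal M$ be the maximum of $\|\mathbf v\|$ on it. Since $\int|z_0|^2dt\le\varepsilon/\gamma$, the smoothing estimate of Appendix B gives

$$\max\|\mathbf v_c\|+\|\operatorname{sech}(x/2)\,v_{c,1}\|_{L^2_{t,x}}\le C\big(\|\mathbf v(t_2)\|+\sqrt\varepsilon\,\mathcal M\big).\tag{26}$$

The discrete component $b=b_2+i\omega_0b_1$ satisfies

$$b_t=i\omega_0b+\text{const}\cdot(z_0+z_0^*)(b-b^*)+O\big(t^{-1/2}\|\operatorname{sech}(x/2)\,v_{c,1}\|_{L^2}+t^{-1}\mathcal M\big).$$

In the equation for $e^{-i\omega_0t}b$, the quadratic terms oscillate with the frequencies $\pm\omega_0$ and $-3\omega_0$. One integration by parts bounds their integral by $C(t_1^{-1/2}+\varepsilon)\mathcal M$. The last term is bounded using (26) and the Cauchy–Schwarz inequality. Altogether,

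$$\mathcal M\le C\|\mathbf v(t_2)\|+C\big(\sqrt\varepsilon+t_1^{-1/2}\big)\mathcal M.$$

For a fixed small $\varepsilon$ and large $t_1$, this gives $\mathcal M\le2C\|\mathbf v(t_2)\|$. Iterating over consecutive intervals, we find that the propagator of (24) satisfies

$$\|\mathcal S(t,t')\|\le C_1(t'/t)^{C_1},\qquad t_0\le t\le t'.\tag{27}$$

*The time $t_0$ depends on $K$ and $\delta$, but $C_1$ does not.*

## VII. Decay law for the wobbling amplitude

Let $N\ge C_1+2$ be an integer and take $K=2N+5$. Then (20) gives $\|R\|_{L^2}=O(t^{-N-2})$. The function $\phi=\Phi+w$ solves (1) if

$$(w,w_t)(t)=\int_t^\infty\mathcal S(t,t')\,\big(0,\;R+6\Phi w^2+2w^3\big)(t')\,dt'.\tag{28}$$

Consider the ball of odd functions with $\|(w,w_t)\|\le t^{-N}$ for $t\ge t_0$. By (27) and the embedding $H^1\subset L^\infty$, the right-hand side of (28) is $O(t^{-N-1})$ on this ball. Its Lipschitz constant there is $O(t_0^{1-N})$. For large $t_0$ it is a contraction, and so (28) has a solution.

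The wobbling amplitude of any solution can be measured by the projection

$$a_\phi(t)=\tfrac34e^{-i\omega_0t}\int\big(\phi-\phi_0-i\phi_t/\omega_0\big)Y\,dx.$$

Reading off the properties of $\Phi$, and choosing $\delta$ small in (23), we arrive at the main result.

**Theorem.** *For every $N\ge2$ and $\epsilon>0$ there exist $t_0$ and an odd finite-energy solution $\phi$ of (1) with the following properties on the whole interval $t_0\le t<\infty$.*

1. *It satisfies $\|(\phi-\phi_0,\phi_t)\|\le\epsilon$ and $\sup_x|\phi-\phi_0|\le Ct^{-1/2}$, with an absolute constant $C$.*

2. *It differs by at most $t^{-N}$ in $H^1\times L^2$ from the approximation $\Phi$ of section V, built with a sufficiently large $K$. In particular, for $|x|\le t^{1/2}$ it equals the truncated wobbling-kink series (7), (11) up to $O(t^{-N})$.*

3. *Its wobbling amplitude obeys*
$$a_\phi(t)=\frac{t^{i\sigma}}{\sqrt{\gamma t}}+O(t^{-1}),\qquad\gamma=\frac{6\sqrt6\,\pi^2}{\sinh^2(\sqrt2\,\pi)},\qquad\sigma=\frac{\zeta_R}{2\zeta_I},\tag{29}$$
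*with $\zeta_R$ and $\zeta_I$ given by (10).*

4. *For $t^{1/2}\le x\le vt$ with fixed $v<c_2=\sqrt{2/3}$, the difference $\phi-1$ equals (15) up to $o(t^{-1})$. At the front $x=c_2t$, for bounded $y$,*
$$\phi=1+\big(\rho^{-1/2+i\sigma}f(y)e^{i\theta_2}+c.c.\big)+o(t^{-1/2}),$$
*where $f$ solves (16).*

If time is counted from $t_0$, so that $t=t_0+\tau$, then (29) becomes

$$|a_\phi|^2=\frac{|a_0|^2}{1+\gamma|a_0|^2\tau}\,\big[1+O(|a_\phi|)\big],\qquad|a_0|^2=\frac1{\gamma t_0}.$$

This is the decay law of Refs. [1,4,5], now valid for all $\tau\ge0$.

## VIII. Concluding remarks

We have shown that the expansion of the wobbling kink describes exact solutions of the φ⁴ equation, to any order and for an infinite time. Moving wobbling kinks follow by a Lorentz boost. The far field differs from that of Ref. [1] in one respect. The linear envelope equation used there gives the correct leading term behind the front, but within a distance $t^{1/2}$ of the front the cubic term is as large as the dispersion.

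The damping mechanism is the one analysed by Sigal and by Soffer and Weinstein [18]. The concentration of radiation near the resonant wavenumber was isolated in Refs. [10,19], for equations where its self-interaction can be treated as a perturbation. In the φ⁴ theory it has to be included in the leading term.

The theorem has limitations. The solution may depend on $N$. Its initial data are small in the energy norm, but they may have an outgoing tail of size about $1/|x|$, and we do not claim smallness in the weighted norms of Ref. [8]. Whether the decay law holds forever for general localised data is not decided here.

We close with the explicit form of the solution on bounded intervals of $x$:

$$\begin{aligned}\phi=\tanh x&+\frac{2\cos(\sqrt3\,t+\sigma\ln t)}{\sqrt{\gamma t}}\operatorname{sech}x\tanh x\\&+\frac1{\gamma t}\Big[(2\tanh x-3x)\operatorname{sech}^2x+2\operatorname{Re}\big(\eta_{20}(x)e^{2i(\sqrt3t+\sigma\ln t)}\big)\Big]+O(t^{-3/2}\ln t).\end{aligned}$$

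## Appendix A: The profile of the front

Here we prove statements (a) and (b) of section IV C. The first integral and the leading asymptotics of (16) are known [15]. We need complete expansions, and also the linearised system.

Put $E=e^{iy^2}$, $g=Ef$ and $h=f'+2iyf$. Equation (16) becomes

$$g'=Eh,\qquad h'=-E^*P,\qquad P=(4\sigma+24|g|^2)g.\tag{A1}$$

The quantity $|h|^2+4\sigma|g|^2+12|g|^4$ is constant, so all solutions are global and bounded. With $g_\pm=E^{\pm1}f_\pm$ and $h_\pm=f_\pm'\pm2iyf_\pm$, the first equation in (18) becomes

$$g_+'=Eh_+,\qquad h_+'=-E^*P_++S_+,\qquad P_+=(4\sigma+4ib+48|g|^2)g_++24g^2g_-.\tag{A2}$$

The equations for $g_-$ and $h_-$ follow by exchanging the subscripts and conjugating all coefficients except $b$.

We use an elementary remark. Integrating $E^my^\mu\ln^ly$ raises the degree by 1 if $m=0$. If $m\ne0$ (the *oscillatory* case), it gives an expansion of degree lower by 1. Now let $M$ be a constant matrix. By variation of constants, if $yZ'-MZ$ is a finite sum of such terms up to $O(y^{-j})$, then so is $Z$, up to $O(y^{-j+\varepsilon})$ for any $\varepsilon>0$.

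*The nonlinear equation at $+\infty$.* Define

$$G=g-\frac{Eh}{2iy},\qquad H=h-\frac{E^*P}{2iy}+\frac{3E^{*2}g^2h^*}{y^2}.$$

Differentiation gives

$$yG'=-i(2\sigma+12|G|^2)G+O(1/y),\qquad yH'=i(2\sigma+24|G|^2)H+O(1/y).$$

Each remainder is $1/y$ times a polynomial in $g$, $h$, their conjugates, $E^{\pm1}$ and $1/y$. It follows that $(|G|^2)'=O(y^{-2})$, and then that

$$G=y^{i\nu}(W_0+Z_1),\qquad H=y^{i\nu'}(h_0+Z_2),\qquad Z_{1,2}=O(1/y),$$

with constants $W_0$, $h_0$ and $\nu'=2\sigma+24|W_0|^2$.

The vector $Z=(Z_1,Z_2,Z_1^*,Z_2^*)$ satisfies $yZ'=MZ$, up to terms at least quadratic in $Z$ and the remainders above. By the remark, an expansion of $(g,h)$ up to $O(y^{-j})$ yields one up to $O(y^{-j-1/2})$. Hence $g$ and $h$ have complete expansions, and by (A1) so do their derivatives.

*The linear system at $+\infty$.* Let $B=2\operatorname{Re}b$. Condition (17) says that $S_+$ has degree at most $B$ in its terms with $m=-1$, and at most $B-1$ in the others. In particular $\int S_+$ has degree at most $B$. Define

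$$G_+=g_+-\frac{Eh_+}{2iy},\qquad H_+=h_+-\frac{E^*P_+}{2iy}+\frac{3E^{*2}(g^2h_-+2gh^*g_+)}{y^2}-\int^yS_+,$$

and $G_-$, $H_-$ correspondingly. Multiply $G_\pm$ by $y^{\mp i\nu}$ and $H_\pm$ by $y^{\mp i\nu'}$, keeping the same names. The resulting vector satisfies

$$yZ'=\big(M+O(1/y)\big)Z+O(y^{B+\varepsilon}),$$

where the rows of $M$ for $G_+$ and $H_+$ are

$$(2b-12i|W_0|^2)G_+-12iW_0^2G_-,\qquad-2bH_++24ih_0(W_0^*G_++W_0G_-).$$

The matrix $M$ is block triangular, and its $G$ block is $2b$ plus a nilpotent matrix. Its eigenvalues are thus $\pm2b$. Gronwall's inequality gives $g_\pm,h_\pm=O(y^{B+\varepsilon})$ for every $\varepsilon>0$, and the remark again gives complete expansions.

Now read (A2) term by term. The oscillatory terms of $g_\pm$ have degree at most $B-1$, and hence so do those of $P_+$. The terms of $h_+$ with $m\ne0,-1$ therefore have degree at most $B-2$. Consequently $f_+$ has degree at most $B$ for $m=-1$, at most $B-1$ for $m=0$, and at most $B-3$ otherwise. These are exactly the conditions of admissibility. The same argument applies to $f_-$, and to $f$ with $B=0$.

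*Behaviour at $-\infty$.* The coefficients $\kappa_j$ in (16) are found recursively. Likewise (18) has a formal nonoscillatory solution of the same degree as its source. Indeed, its leading part is an Euler operator, and the other terms lower the degree by 2. Borel's lemma turns these series into functions that solve the equations up to rapidly decaying errors.

The substitution above, with $f=0$, shows that the homogeneous system (A2) with $g=0$ has a propagator bounded by $C\max(y/y',y'/y)^B$ near $-\infty$. In particular it has no nonzero rapidly decaying solution, as used in section IV D.

The terms involving $f$ have a Lipschitz constant $O(y^{-2})$. The errors can therefore be removed by integrating from $-\infty$, by a contraction in the norm $\sup|y|^j|\cdot|$ with any $j>B$. By uniqueness the correction decays faster than every power. Continuing the solutions to $+\infty$ proves (a) and (b).

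## Appendix B: Local smoothing

Let $\Lambda=\operatorname{sech}(x/2)$, and let $P_c$ project odd functions orthogonally to $Y$. The Jost solution of $(L-4-k^2)e_k=0$ is [3]

$$e_k=(-\partial_x+2\phi_0)(-\partial_x+\phi_0)e^{ikx}=(3\phi_0^2-1-k^2-3ik\phi_0)e^{ikx}.\tag{B1}$$

On odd functions, viewed on the half-line, the resolvent has the kernel $\varphi_k(x_<)e_k(x_>)/e_k(0)$ with $\operatorname{Im}k\ge0$. Here $\varphi_k$ is the solution with $\varphi_k(0)=0$ and $\varphi_k'(0)=1$. Its Volterra equation gives

$$|\varphi_k|\le C\,\frac{1+x}{1+|k|}\,e^{x\operatorname{Im}k}.$$

In the closed upper half-plane, $e_k(0)=-(1+k^2)$ vanishes only at $k=i$, and $P_c$ removes this pole. Hence $\mathcal R_\lambda=(L-\lambda^2)^{-1}P_c$ satisfies

$$\|\Lambda\mathcal R_\lambda\Lambda\|_{L^2\to L^2}\le C/(1+|\lambda|),\qquad\operatorname{Im}\lambda\ne0.\tag{B2}$$

We use Kato's theorem [17]. If $A$ is self-adjoint, $\mathsf B$ is bounded, and $\mathsf B(A-\lambda)^{-1}\mathsf B^*$ is uniformly bounded off the real axis, then $\|\mathsf Be^{-itA}\mathbf v\|_{L^2_t}\le C\|\mathbf v\|$.

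Take $A=iJ$ on the range of $P_c$, with the equivalent norm $(\langle Lv_1,v_1\rangle+\|v_2\|_{L^2}^2)^{1/2}$. Take $\mathsf B\mathbf v=\Lambda\mathbf v\in L^2\times L^2$. Up to phases, the entries of $\mathsf B(A-\lambda)^{-1}\mathsf B^*$ are

$$\Lambda\mathcal R_\lambda\Lambda,\qquad\lambda\Lambda\mathcal R_\lambda\Lambda,\qquad\lambda\Lambda L^{-1}\mathcal R_\lambda\Lambda.$$

For $|\lambda|\le1$ they are bounded by the spectral theorem. For $|\lambda|\ge1$ they are bounded by (B2) and the identity $\lambda^2L^{-1}\mathcal R_\lambda=\mathcal R_\lambda-L^{-1}P_c$.

Now let $\partial_t\mathbf v_c=J\mathbf v_c+P_c(0,\Lambda F)+P_c\mathbf G$ on $[t_1,t_2]$. Kato's estimate, its dual, and Plancherel's theorem in $t$ for the Duhamel term give

$$\max\|\mathbf v_c\|+\|\Lambda v_{c,1}\|_{L^2_{t,x}}\le C\Big(\|\mathbf v_c(t_2)\|+\|F\|_{L^2_{t,x}}+\int\|\mathbf G\|\,dt\Big).$$

Applied to (25), this is (26).

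## Appendix C: The coefficient ζ

Let $e=\operatorname{sech}^2x\tanh x$ and $h=\phi_0Y^2$, and let $\mathcal R$ be the outgoing inverse of $L-12$. The elementary integrals we need are

$$\int e^2=\tfrac4{15},\qquad\int eh=\tfrac4{35},\qquad\int hx\operatorname{sech}^2x=\tfrac7{45},\qquad\int eY=\tfrac\pi8,\qquad\int Y^2=\tfrac23.$$

Since $\eta_{20}=-6\mathcal Rh$ and $h=-e-\frac16(L-12)e$, Eq. (9) gives

$$\zeta=-\tfrac{38}{35}-36\int h\mathcal Rh=-2-36\int e\mathcal Re.$$

Integrating by parts with (B1),

$$\int e\,e_k\,dx=\frac34\int(\operatorname{sech}^4x)'e^{ikx}dx=-\frac{i\pi k^2(k^2+4)}{8\sinh(\pi k/2)}.$$

The spectral measure of the $e_k$ is $dk/[2\pi(k^2+1)(k^2+4)]$. Including the contribution of $Y$, we find

$$\int e\mathcal Re=-\frac{\pi^2}{384}+\frac\pi{128}\int_{-\infty}^\infty\Big[1+\frac{1/3}{k^2+1}+\frac{32/3}{k^2+4\kappa^2}\Big]\frac{k^2\,dk}{\sinh^2(\pi k/2)},$$

where the outgoing condition means $\kappa\to i\sqrt2$ from $\operatorname{Re}\kappa>0$.

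Let $\Psi(\kappa)=\sum_{n\ge0}(n+\kappa)^{-2}$ be the trigamma function. Differentiating Binet's formula for the digamma function and integrating by parts gives

$$\int_{-\infty}^\infty\frac{k^2\,dk}{(k^2+4\kappa^2)\sinh^2(\pi k/2)}=\frac4\pi\Big[\kappa\Psi(\kappa)-1-\frac1{2\kappa}\Big].$$

At $\kappa=\frac12$ this equals $\pi-8/\pi$. Also $\int k^2\sinh^{-2}(\pi k/2)\,dk=8/(3\pi)$. The first two terms in the square bracket therefore cancel $-\pi^2/384$, and

$$\zeta=10-3\sqrt2\,i-12\sqrt2\,i\,\Psi(i\sqrt2).$$

Its real part follows from the series for $\Psi$, and its imaginary part from the reflection formula. The result is (10).
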